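\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Muckenhoupt--Wheeden problem for rough kernels]
{The Muckenhoupt--Wheeden problem for rough singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all homogeneous singular integrals with bounded angular part map $L^1(M_\Phi w)$ to $L^{1,\infty}(w)$ for every weight $w$ if and only if $\int_1^\infty dt/\Phi(t)<\infty$. In particular, the majorant $M^3w$ is sufficient and $M^2w$ is not. We also show that the sharp growth of their weak type $(1,1)$ norm is $[w]_{A_1}^2$. The upper bounds hold for maximal truncations and for the critical Bochner--Riesz multiplier.
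\end{abstract}

\maketitle

\section{Introduction}
Let $\Phi$ be a Young function, that is, a strictly increasing convex function on $[0,\infty)$ with $\Phi(0)=0$. For a weight $w$ on $\R^n$ and a cube $Q$, set
$$\|w\|_{\Phi,Q}=\inf\{\lambda>0:\av{\Phi(w/\lambda)}_Q\le1\},\qquad M_\Phi w(x)=\sup_{Q\ni x}\|w\|_{\Phi,Q},$$
where $\av{\cdot}_Q$ is the mean over $Q$. Young functions denoted by $\Phi$ are normalized by $\Phi(1)=1$. The choice $\Phi(t)=t$ gives the Hardy--Littlewood operator $M$, and $t\log^k(e+t)$ gives an operator comparable to the iterate $M^{k+1}$; see \cite{P3}.

For an operator $T$, let $\cN_\Phi(T)$ be the least constant such that
\begin{equation}\label{MW}
\|Tf\|_{L^{1,\infty}(w)}\le \cN_\Phi(T)\int_{\R^n}|f|\,M_\Phi w
\end{equation}
for all weights $w$. Here and below, $f$ is bounded and compactly supported. With $[w]_{A_1}=\|Mw/w\|_\infty$, put also
$$\varphi_T(t)=\sup_{[w]_{A_1}\le t}\|T\|_{L^1(w)\to L^{1,\infty}(w)}\qquad(t\ge1).$$

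Fefferman and Stein \cite{FS} proved \eqref{MW} for $T=M$ and $\Phi(t)=t$. Muckenhoupt and Wheeden conjectured the same inequality for the Hilbert transform $H$, and Reguera and Thiele \cite{RT} found a counterexample. This leaves two problems for a given singular integral: to find the admissible $\Phi$, and to find the growth of $\varphi_T$.

For smooth kernels both quantities have been studied closely. P\'erez \cite{P1} proved \eqref{MW} with the majorant $M^2w$, and even with $\Phi(t)\eqsim t\log^\varepsilon(e+t)$. By \cite{DLR} and \cite{CLO}, the critical growth of $\Phi$ is $t\log\log t$, up to a triple logarithm. The estimate $\varphi_T(t)\le Ct\log(e+t)$ is due to Lerner, Ombrosi and P\'erez \cite{LOP}. After the first superlinear lower bound in \cite{NRVV}, Lerner, Nazarov and Ombrosi \cite{LNO} showed that $\varphi_H(t)\eqsim t\log(e+t)$.

Now let $n\ge2$, let $\Omega\in L^\infty(S^{n-1})$ have mean zero, and write $x'=x/|x|$. The rough singular integral and its maximal truncation are
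$$T_\Omega f(x)=\lim_{\varepsilon\to0}\int_{|y|>\varepsilon}\frac{\Omega(y')}{|y|^n}f(x-y)\,dy,\qquad
T_\Omega^* f(x)=\sup_{\varepsilon>0}\Big|\int_{|y|>\varepsilon}\frac{\Omega(y')}{|y|^n}f(x-y)\,dy\Big|.$$
The unweighted weak type $(1,1)$ of $T_\Omega$ is a theorem of Seeger \cite{S}, preceded in low dimensions by \cite{Ch,CR,Ho}. For $T_\Omega^*$ it was obtained only recently by Lai \cite{La}.

Vargas \cite{V} and Fan and Sato \cite{FaS} proved weighted weak type inequalities for $T_\Omega$. Their majorants are built from $(Mw^r)^{1/r}$ with $r>1$, and we know of no earlier endpoint inequality with an iterate of $M$. The best quantitative bound so far, due to Li, P\'erez, Rivera-R\'ios and Roncal \cite{LPRR}, is
\begin{equation}\label{lprr}
\|T_\Omega\|_{L^1(w)\to L^{1,\infty}(w)}\le C\|\Omega\|_\infty[w]_{A_1}[w]_{A_\infty}\log(e+[w]_{A_\infty}),
\end{equation}
where $[w]_{A_\infty}=\sup_Qw(Q)^{-1}\int_QM(w\chi_Q)\le[w]_{A_1}$. See \cite{CLW,CW} for recent extensions of the weighted endpoint theory. Thus the growth of $\varphi_T$ for rough kernels could be anywhere between $t\log t$ and $t^2\log t$. For $p>1$, on the other hand, it is shown in \cite{LPRR} that $T_\Omega$ admits the same majorants as a smooth operator. For example, $M^2w$ works in $L^p$ when $1<p<2$.

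We solve both problems for rough kernels, and the answers differ from the smooth case. The proof covers a scale of kernels that starts with the bounded ones and approaches the Dini class. Put $\|\Omega\|_0=\|\Omega\|_\infty$, and for $0<a<1$ put
$$\|\Omega\|_a=\|\Omega\|_\infty+\sup_{\theta_1\ne\theta_2}|\Omega(\theta_1)-\Omega(\theta_2)|\log^a\Big(e+\frac1{|\theta_1-\theta_2|}\Big).$$
For $0\le a<1$, let
$$c_{\Phi,a}=1+\int_1^\infty\frac{dt}{\Phi(t)\log^a(e+t)}\in[1,\infty].$$
Unless stated otherwise, the constants $c,C>0$ depend only on $n$ and $a$.

\begin{theorem}\label{main}
Let $n\ge2$ and $0\le a<1$.
\begin{enumerate}
\item[(i)] For every $\Omega$ of mean zero and every $\Phi$,
$$\cN_\Phi(T_\Omega^*)\le C\|\Omega\|_a\,c_{\Phi,a}.$$
\item[(ii)] There is a single $\Omega$ of mean zero with $\|\Omega\|_a\le C$ such that
$$\cN_\Phi(T_\Omega)\ge c\,c_{\Phi,a}\quad\text{for every }\Phi.$$
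\end{enumerate}
\end{theorem}

Taking $a=0$, we see that \eqref{MW} holds for all rough singular integrals exactly when $\int_1^\infty dt/\Phi(t)<\infty$. So it holds with $M^3w$, and with $\Phi(t)\eqsim t\log t\,(\log\log t)^{1+\varepsilon}$ for $\varepsilon>0$. It fails for $\varepsilon=0$. In particular, P\'erez's inequality with $M^2w$ is false for rough kernels at $p=1$, although it is true for $1<p<2$.

\begin{theorem}\label{A1}
Let $n\ge2$ and $0\le a<1$. For every $\Omega$ of mean zero,
\begin{equation}\label{A1up}
\|T^*_\Omega\|_{L^1(w)\to L^{1,\infty}(w)}\le C\|\Omega\|_a[w]_{A_1}[w]_{A_\infty}^{1-a}.
\end{equation}
For the kernel in Theorem \ref{main}(ii), $\varphi_{T_\Omega}(t)\eqsim t^{2-a}$ for all $t\ge1$.
\end{theorem}

Hence the logarithm in \eqref{lprr} can be removed, and the resulting quadratic bound is optimal. Moreover, every exponent in $(1,2)$ is attained by a continuous kernel.

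The upper bounds extend to the Bochner--Riesz operator $B$ with multiplier $(1-|\xi|^2)_+^{(n-1)/2}$, for which \eqref{lprr} was also proved in \cite{LPRR}.

\begin{theorem}\label{BR}
Let $n\ge2$. Then $\cN_\Phi(B)\le Cc_{\Phi,0}$ for every $\Phi$, and
$$\|B\|_{L^1(w)\to L^{1,\infty}(w)}\le C[w]_{A_1}[w]_{A_\infty}.$$
\end{theorem}

We do not know whether Theorem \ref{BR} is sharp, and we do not treat the borderline case $a=1$.

\section{Proof of the upper bounds}
\subsection{An overview of the proof}
Assume that $\|\Omega\|_a\le1$ and $c_{\Phi,a}<\infty$. Fix a non-negative $\eta\in C_c^\infty((1/4,1))$ with $\sum_j\eta(2^{-j}r)=1$ for $r>0$, and set
$$K_j(x)=\eta(2^{-j}|x|)\frac{\Omega(x')}{|x|^n},\qquad T^\natural f=\sup_k\Big|\sum_{j\ge k}K_j*f\Big|.$$
Then $|T^*_\Omega f-T^\natural f|\le CMf$. For a dyadic cube $Q$ of side $2^{j(Q)}$ and $s\ge1$, let $Q_s$ be the concentric triple of the dyadic cube of side $2^{j(Q)+s}$ containing $Q$. If $b$ is supported in $Q$, then $K_{j(Q)+s}*b$ is supported in $Q_s$.

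We apply the Calder\'on--Zygmund decomposition. The bad part is estimated separately for each gap $s$ between the scale of the kernel and the scale of the cube. Lebesgue measure estimates decay exponentially in $s$, so they remain useful wherever $w$ exceeds its local Orlicz norm by a factor of at most $2^{\gamma s}$, with $\gamma$ small. The rest of $w$ produces the constant $c_{\Phi,a}$.

The good part is handled by the following inequality. For $T_\Omega$ it is contained in \cite{LPRR}. We prove it for $T^\natural$ in the Appendix.

\begin{prop}\label{Lp}
Let $\|\Omega\|_\infty\le1$, $1<p<\infty$, $\beta>p-1$ and $\Psi(t)=t\log^\beta(e+t)$. For every weight $w$ and every bounded $h$ with compact support,
$$\int(T^\natural h)^pw\le C_{n,p,\beta}\int|h|^pM_\Psi w.$$
\end{prop}

Write $L(t)=\Phi(t)/t$. This function is non-decreasing and $L(1)=1$. Splitting the integral in $c_{\Phi,a}$ at the points $2^{\gamma s}$ gives, for $\gamma>0$,
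\begin{equation}\label{sum}
\sum_{s\ge1}\frac{s^{-a}}{L(2^{\gamma s})}\le C_\gamma c_{\Phi,a}.
\end{equation}
Also, for $t\ge1$,
$$\log^{1-a}(e+t)\le C\Big(1+\int_1^t\frac{du}{u\log^a(e+u)}\Big)\le Cc_{\Phi,a}L(t).$$
Thus $\Psi(t)=t\log^{1-a}(e+t)$ satisfies $\Psi\le Cc_{\Phi,a}(1+\Phi)$, and by convexity
\begin{equation}\label{compare}
M_\Psi w\le Cc_{\Phi,a}M_\Phi w.
\end{equation}

\subsection{Estimates for Lebesgue measure}
We use the two main estimates of Seeger \cite[Section 2]{S} in the following form. There are $\delta_0=\delta_0(n)\in(0,1]$ and kernels $\Gamma_j^s$, for $j\in\mathbb Z$ and $s\ge1$, with the property below. Let $\cA$ be a family of disjoint dyadic cubes with $\sum_{Q\in\cA}|Q|<\infty$, and let
\begin{equation}\label{atoms}
\operatorname{supp}b_Q\subset Q,\qquad\int b_Q=0,\qquad\|b_Q\|_1\le|Q|.
\end{equation}
Put $u_Q=K_{j(Q)+s}*b_Q$ and $u_Q'=\Gamma^s_{j(Q)+s}*b_Q$. Then
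\begin{equation}\label{seeger}
\Big\|\sum_{Q\in\cA}u'_Q\Big\|_2^2+\sum_{Q\in\cA}\|u_Q-u'_Q\|_1\le C2^{-\delta_0s}\sum_{Q\in\cA}|Q|.
\end{equation}
Only $\|\Omega\|_\infty\le1$ is needed here. For small $s$ one may take $\Gamma_j^s=0$.

We need a maximal version of \eqref{seeger}. It follows from the Rademacher--Menshov argument, which was used for similar purposes in \cite{KL,La}.

\begin{prop}\label{RM}
Assume \eqref{atoms} and let $\delta=\delta_0/2$. For $s\ge1$ and $0<\theta\le1$,
$$\Big|\Big\{\sup_k\Big|\sum_{Q\in\cA:\,j(Q)\ge k}u_Q\Big|>\theta\Big\}\Big|\le C\theta^{-2}2^{-\delta s}\sum_{Q\in\cA}|Q|.$$
\end{prop}

\begin{proof}
Since $\sum|u_Q|$ is integrable, we may assume that $\cA$ is finite. By the three lattice theorem \cite{LN}, the triples of dyadic cubes split into $3^n$ families, in each of which two cubes are either nested or disjoint. We may therefore assume that all the cubes $Q_s$, $Q\in\cA$, belong to one such family.

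Let $\nu(Q)$ be the number of distinct cubes $P_s$, $P\in\cA$, that contain $Q_s$. Put $N=2^{(n+1)s}$ and $\mathcal E=\{\sum_Q\chi_{Q_s}>N\}$. Then $|\mathcal E|\le3^n2^{-s}\sum|Q|$.

The cubes $Q_s$ containing a given point form a chain, and $\nu(Q)$ increases as they shrink. Hence, at a point outside $\mathcal E$, each sum $\sum_{j(Q)\ge k}u_Q$ equals $\sum_{\nu(Q)\le m}u_Q$ for some $m\le N$. The set $\{1,\dots,m\}$ is a disjoint union of dyadic blocks $I\subset\{1,\dots,N\}$ of distinct lengths. Therefore
$$\sup_{m\le N}\Big|\sum_{\nu(Q)\le m}u_Q'\Big|^2\le(1+\log_2N)\sum_I\Big|\sum_{\nu(Q)\in I}u'_Q\Big|^2,$$
where $I$ runs over all the dyadic blocks. Blocks of equal length are disjoint, so \eqref{seeger} bounds the integral of the right-hand side by $Cs^22^{-\delta_0s}\sum|Q|$. The terms $u_Q-u'_Q$ are summed absolutely by \eqref{seeger}. Chebyshev's inequality finishes the proof.
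\end{proof}

\subsection{Passage to an arbitrary weight}
The next proposition replaces the interpolation arguments of \cite{V,FaS}.

\begin{prop}\label{transfer}
Let $\cQ$ be a family of dyadic cubes and let $\mu_Q>0$. Assume that $v_Q=\inf_QM_\Phi w\in(0,\infty)$ for $Q\in\cQ$, and set
$$\cQ_m=\{Q\in\cQ:2^m\le v_Q<2^{m+1}\}\qquad(m\in\mathbb Z).$$
Suppose that for all $s\ge1$ and $\cA\subset\cQ$ we are given functions $U_s(\cA)\ge0$ such that, for some $C_0$ and $0<\delta\le1$,
\begin{align}
U_s(\cA)&\le C_0s^{-a}\sum_{Q\in\cA}\frac{\mu_Q}{|Q_s|}\chi_{Q_s},\label{size}\\
|\{U_s(\cA)>\theta\}|&\le C_0\theta^{-2}2^{-\delta s}\sum_{Q\in\cA}\mu_Q\qquad(0<\theta\le1).\label{decay}
\end{align}
Then, with $C$ depending also on $C_0$ and $\delta$,
$$w\Big\{\sum_{s\ge1}\sum_{m\in\mathbb Z}U_s(\cQ_m)>2\Big\}\le Cc_{\Phi,a}\sum_{Q\in\cQ}\mu_Qv_Q.$$
\end{prop}

\begin{proof}
Let $\gamma=\delta/2$ and $G_{s,m}=\{2^{m-\gamma s}\le w\le2^{m+1+\gamma s}\}$.

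Take $Q\in\cQ_m$. Outside $G_{s,m}$, either $w<2^{-\gamma s}v_Q$ or $w>2^{\gamma s}v_Q$. In the second case $w\le v_Q\Phi(w/v_Q)/L(2^{\gamma s})$. Since $Q\subset Q_s$, we have $\|w\|_{\Phi,Q_s}\le v_Q$. Consequently,
$$\frac1{|Q_s|}\int_{Q_s\setminus G_{s,m}}w\le v_Q\Big(2^{-\gamma s}+\frac1{L(2^{\gamma s})}\Big).$$
By \eqref{size} and \eqref{sum},
\begin{equation}\label{off}
\sum_{s,m}\int_{\R^n\setminus G_{s,m}}U_s(\cQ_m)\,w\le Cc_{\Phi,a}\sum_Q\mu_Qv_Q.
\end{equation}

For a fixed $s$, a point lies in at most $3s$ of the sets $G_{s,m}$. Thus, if $\sum_{s,m}U_s(\cQ_m)\chi_{G_{s,m}}>1$ at $x$, then for some $s$ and $m$ we have $x\in G_{s,m}$ and $U_s(\cQ_m)(x)>1/(6s^3)$. By \eqref{decay}, the $w$-measure of the set of such $x$ is at most
$$C\sum_{s,m}2^{m+\gamma s}s^62^{-\delta s}\sum_{Q\in\cQ_m}\mu_Q\le C\sum_Q\mu_Qv_Q.$$
Together with \eqref{off}, this proves the proposition.
\end{proof}

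\subsection{Proof of Theorem \ref{main}(i) and of \eqref{A1up}}
We may assume that $w\not\equiv0$ and $\int|f|M_\Phi w<\infty$. Let $\cQ$ be the family of maximal dyadic cubes with $\av{|f|}_Q>1$. Write
$$f=h+b,\qquad b=\sum_{Q\in\cQ}b_Q,\qquad b_Q=(f-\av{f}_Q)\chi_Q.$$
Then $|h|\le2^n$ and $\|b_Q\|_1\le2^{n+1}|Q|$. Also $0<v_Q<\infty$ and $\sum_Q|Q|v_Q\le\int|f|M_\Phi w$. Set $\mathcal O=\bigcup_Q3Q$. Since $Mw\le M_\Phi w$, the Fefferman--Stein inequality gives
\begin{equation}\label{exc}
w(\mathcal O)+w\{Mf>1\}\le C\int|f|M_\Phi w.
\end{equation}

Let $\widetilde w=w\chi_{\R^n\setminus\mathcal O}$ and $\Psi(t)=t\log^{1-a}(e+t)$. If a cube $P$ meets both $Q\in\cQ$ and $\R^n\setminus\mathcal O$, then $Q\subset3P$. Hence $\sup_QM_\Psi\widetilde w\le3^n\inf_QM_\Psi w$. Applying Proposition \ref{Lp} with $p=1+(1-a)/2$, and then \eqref{compare}, we get
\begin{equation}\label{good}
\widetilde w\{T^\natural h>1\}\le C\int|h|M_\Psi\widetilde w\le C\int|f|M_\Psi w\le Cc_{\Phi,a}\int|f|M_\Phi w.
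\end{equation}

For the bad part, put $\mu_Q=|Q|$ and
$$U_s(\cA)=\sup_k\Big|\sum_{Q\in\cA:\,j(Q)\ge k}K_{j(Q)+s}*b_Q\Big|.$$
The oscillation of $K_j$ on any cube of side $2^{j-s}$ is at most $Cs^{-a}2^{-jn}$. Since $\int b_Q=0$, this yields \eqref{size}. Proposition \ref{RM} yields \eqref{decay}.

Outside $\mathcal O$, we have $K_j*b_Q=0$ for $j\le j(Q)$, and therefore
$$T^\natural b\le\sum_{s\ge1}\sum_mU_s(\cQ_m).$$
Combining Proposition \ref{transfer} with \eqref{exc} and \eqref{good}, we obtain
$$w\{T_\Omega^*f>C\}\le Cc_{\Phi,a}\int|f|M_\Phi w.$$
By homogeneity, Theorem \ref{main}(i) follows.

To prove \eqref{A1up}, we use the sharp reverse H\"older inequality \cite{HP}. It says that $\av{w^r}_Q^{1/r}\le2\av{w}_Q$ for $r=1+1/(C_n[w]_{A_\infty})$. For $\Phi(t)=t^r$, this gives $M_\Phi w\le2[w]_{A_1}w$. On the other hand,
$$c_{\Phi,a}\le1+\int_0^\infty e^{-(r-1)u}u^{-a}\,du\le C[w]_{A_\infty}^{1-a}.$$
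Thus \eqref{A1up} follows from Theorem \ref{main}(i).

\subsection{Proof of Theorem \ref{BR}}
By the asymptotics of Bessel functions, the kernel of $B$ equals $\sum_{j\ge1}B_j+O((1+|x|)^{-n-1})$, where
$$B_j(x)=c_n\eta(2^{-j}|x|)|x|^{-n}\cos(|x|-\theta_n).$$
The error term contributes at most $CMf$. We follow Christ's $L^2$ argument \cite{Ch}. Stationary phase gives
$$|\widehat{B_j}(\xi)|\le C_N2^{-j(n-1)/2}\big(1+2^j\big||\xi|-1\big|\big)^{-N}\quad\text{for every }N.$$
By Fourier inversion in polar coordinates, for $1\le i\le j$,
\begin{equation}\label{christ}
|B_j*B_i(x)|\le C2^{-i(n-1)/2}2^{-j(n+1)/2}(1+|x|)^{-(n-1)/2}\chi_{\{|x|\le2^{j+1}\}}.
\end{equation}

Select the maximal dyadic cubes of side at least $1$ with $\av{|f|}_Q>1$, and let $\mathcal O$ be the union of their triples. Then \eqref{exc} holds. Let $\cQ$ consist of the selected cubes and of the dyadic unit cubes that lie outside them and satisfy $\int_Q|f|>0$. Put
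$$\mu_Q=\int_Q|f|\le2^n|Q|,\qquad U_s(\cA)=\Big|\sum_{Q\in\cA}B_{j(Q)+s}*(f\chi_Q)\Big|.$$
Estimate \eqref{size} with $a=0$ is clear.

To check \eqref{decay}, for $i\ge s$ let $F_i$ be the sum of $f\chi_Q$ over $Q\in\cA$ with $j(Q)=i-s$. The integral of $|F_i|$ over a ball of radius $r\ge2^{i-s}$ is at most $Cr^n$. So \eqref{christ} gives
$$\|B_j*B_i*F_i\|_\infty\le C\big(2^{-sn}2^{(i-j)(n+1)/2}+2^{-i(n-1)/2}\big)\qquad(s\le i\le j).$$
Hence
$$\|U_s(\cA)\|_2^2\le2\sum_{s\le i\le j}\|F_j\|_1\|B_j*B_i*F_i\|_\infty\le C2^{-s/2}\sum_{Q\in\cA}\mu_Q,$$
which implies \eqref{decay}.

Outside $\mathcal O$, we have $|\sum_jB_j*f|\le\sum_{s,m}U_s(\cQ_m)$. Proposition \ref{transfer} now gives $\cN_\Phi(B)\le Cc_{\Phi,0}$. The $A_1$ bound follows as in the previous subsection.

\section{Proof of the lower bounds}
\subsection{An overview of the proof}
Kernels concentrated on thin sets of directions have been used in other counterexamples; see \cite{GHR}. Our kernel is concentrated near rational directions, and the positive part of our function $f$ is concentrated near integer points. Seen from a point very close to $\mathbb Z^n$, this positive part is integrated with almost no cancellation over many scales.

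We construct disjoint sets $E_1,\dots,E_\nu$ such that $f$ has mass density about $N_k^{a-1}$ on roughly $N_k$ scales around $E_k$. Each of these scales contributes with amplitude $N_k^{-a}$, so $T_\Omega f\ge c$ on every $E_k$. The sets $E_k$ become denser only where $f$ does, which allows us to place a large weight on all of them at once while $M_\Phi w$ stays bounded on the support of $f$.

\subsection{Construction of the kernel}
Let $\rho$ be a large power of $2$, depending only on $n$. Set $N_0=0$, and for $k\ge1$ set
$$N_k=\lceil\rho^{nk/(1-a)}\rceil,\qquad \ell_k=\rho2^{N_{k-1}},\qquad\varepsilon_k=2^{-3N_k}.$$
Then $\rho^{nk}\le N_k^{1-a}\le2\rho^{nk}$ and $N_{k+1}\ge\rho^nN_k/2$. We take $\rho\ge4$ so large that
\begin{equation}\label{sep}
\sqrt n\,2^{3N_{k-1}}\ell_k\le2^{N_k/4}\qquad(k\ge1).
\end{equation}

Let $D_k=\{m':m\in\mathbb Z^n,\ 0<|m|_\infty\le2^{N_k}\}$. On $S^{n-1}$, define
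$$\psi_k(\theta)=\min\Big\{1,\Big(2-\frac{\dist(\theta,D_k)}{2\sqrt n\,\varepsilon_k}\Big)_+\Big\},\qquad \omega_k=\psi_k\prod_{j<k}(1-\psi_j).$$
Note that $0\le\omega_k\le\psi_k$ and $\sum_k\omega_k\le1$. Since $\#D_k\le C2^{nN_k}$ and $n\ge2$,
\begin{equation}\label{small}
\int_{S^{n-1}}\psi_k\le C2^{nN_k}\varepsilon_k^{n-1}\le C2^{-N_k}.
\end{equation}
The functions $\omega_k$ and $\prod_{j\le k}(1-\psi_j)$ have Lipschitz constants at most $C2^{3N_k}$. The constants in these two bounds depend only on $n$.

Let $\bar\omega_k$ be the mean value of $\omega_k$ on the sphere, and set
$$\Omega_k=\omega_k-\bar\omega_k,\qquad\Omega=\sum_{k\ge1}N_k^{-a}\Omega_k.$$
Then $\sum_k|\Omega_k|\le2$, so $\Omega$ is bounded and has mean zero. If $a>0$ and $|\theta_1-\theta_2|=2^{-s}$ with $s\ge1$, then
$$|\Omega(\theta_1)-\Omega(\theta_2)|\le\sum_{N_k\ge s/6}N_k^{-a}+C\sum_{N_k<s/6}2^{3N_k-s}\le Cs^{-a}.$$
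Thus $\|\Omega\|_a\le C$.

\subsection{Construction of the function}
Call a dyadic cube of side $2^{N_k}$ a \emph{$k$-block}, and a dyadic cube of side $\ell_k$ a \emph{$k$-cell}. Fix $\nu\ge1$. We define sets $Z_\nu\supset Z_{\nu-1}\supset\dots\supset Z_0$, where $Z_k$ is a union of $k$-blocks.

Start with $Z_\nu=[0,2^{N_\nu})^n$. Given $Z_k$, divide it into $k$-cells. In each cell keep only the $(k-1)$-block that has the same lowest corner as the cell. The union of the kept blocks is $Z_{k-1}$. Each step keeps the fraction $\rho^{-n}$ of the measure. Hence, for every $i$-cell $R\subset Z_i$,
\begin{equation}\label{dens}
|Z_k\cap R|=\rho^{-n(i-k)}|R|\qquad(0\le k\le i).
\end{equation}
In particular, $|Z_k|=\rho^{nk}|Z_0|$.

The set $Z_0$ is a union of unit cubes $z+[0,1)^n$ with $z\in\mathbb Z^n$. Summing over these $z$, put
$$f_+=\varepsilon_\nu^{-n}\sum_z\chi_{z+[0,\varepsilon_\nu)^n},\qquad f=f_+-\chi_{Z_0}.$$
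Then $f$ has mean zero on each dyadic unit cube, and $\|f\|_1\le2|Z_0|$.

For $1\le k\le\nu$, let $X_k\subset\mathbb Z^n$ be the set of centers of the $k$-cells in $Z_k$, and define
$$E_k=X_k+[0,\varepsilon_k)^n.$$
We have $E_k\subset Z_k$ and
\begin{equation}\label{far}
\dist_\infty(E_k,Z_{k-1})\ge\ell_k/4\ge1,
\end{equation}
where $\dist_\infty$ is the distance in the maximum norm. So the sets $E_k$ are pairwise disjoint.

\subsection{Estimate of the singular integral}
In this subsection all constants depend only on $n$, and not on $\rho$.

\begin{prop}\label{below}
If $\rho$ is large enough, there is $c_0>0$ such that $T_\Omega f\ge c_0$ on $E_k$ for all $1\le k\le\nu$.
\end{prop}

\begin{proof}
Fix $x\in E_k$. By \eqref{far}, $\dist(x,Z_0)\ge1$. Thus all the integrals below converge absolutely, and $T_\Omega f(x)=\sum_jN_j^{-a}T_{\Omega_j}f(x)$.

For $j\ge1$, let $V_j$ be the union of the unit cubes of $Z_0$ at distance at most $2^{4N_j}$ from $x$. We claim that
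\begin{equation}\label{each}
T_{\Omega_j}f(x)\ge\int_{V_j}\frac{\omega_j((x-y)')}{|x-y|^n}f_+(y)\,dy-CN_j2^{-N_j}.
\end{equation}
The gradient of $\Omega_j(u')|u|^{-n}$ is bounded by $C2^{3N_j}|u|^{-n-1}$. Since $f$ has mean zero on each unit cube, the set $Z_0\setminus V_j$ contributes at most $C2^{3N_j}2^{-4N_j}$ in absolute value. On $V_j$, the negative terms are
$$\int_{V_j}\frac{\omega_j((x-y)')}{|x-y|^n}\,dy\qquad\text{and}\qquad\bar\omega_j\int_{V_j}\frac{f_+(y)}{|x-y|^n}\,dy.$$
By \eqref{small}, each of them is at most $CN_j2^{-N_j}$. This proves \eqref{each}.

The integral in \eqref{each} is non-negative for every $j$. We now bound it from below for $j=k$. Let $P$ be the $k$-block containing $x$. Then $P\cap Z_0\subset V_k$. If $y\in P$ and $f_+(y)\ne0$, then $x-y=m+e$ with $m\in\mathbb Z^n$, $0<|m|_\infty\le2^{N_k}$ and $|e|\le\sqrt n\,\varepsilon_k$. It follows that $|(x-y)'-m'|\le2\sqrt n\,\varepsilon_k$, so $\psi_k((x-y)')=1$. At such points the integrand in \eqref{each} equals $G(y)f_+(y)$, where
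$$G(y)=|x-y|^{-n}\prod_{j<k}\big(1-\psi_j((x-y)')\big).$$

Let $W$ be the union of the $k$-cells in $P$ at distance at least $2^{N_k/2}$ from $x$. By \eqref{sep}, the oscillation of $G$ on such a cell $R$ is at most $C2^{-N_k/4}\inf_{y\in R}|x-y|^{-n}$. By \eqref{dens}, $\int_Rf_+=\rho^{-nk}|R|$. Therefore
$$\int_WGf_+\ge\rho^{-nk}\int_W\Big(1-\sum_{j<k}\psi_j((x-y)')-C2^{-N_k/4}\Big)\frac{dy}{|x-y|^n}.$$

The set $W$ contains one orthant of the annulus $2^{N_k/2+1}\le|x-y|<2^{N_k-1}$, and it lies in the annulus $1\le|x-y|\le\sqrt n\,2^{N_k}$. Using polar coordinates and \eqref{small}, we obtain
$$\int_WGf_+\ge\rho^{-nk}N_k\big(c-C2^{-N_1/4}\big).$$
Since $N_k^{1-a}\ge\rho^{nk}$ and $N_1\ge\rho^n$, summing \eqref{each} over $j$ gives, for large $\rho$,
$$T_\Omega f(x)\ge c-C2^{-N_1/4}-C\sum_jN_j2^{-N_j}\ge c/2.\qedhere$$
\end{proof}

From now on $\rho$ is fixed.

\subsection{Construction of the weight and estimate of the maximal operator}
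Given $\Phi$, put $\tau_k=(\ell_k/\varepsilon_k)^n\le2^{4nN_k}$ and
$$w=\sum_{k=1}^\nu\Phi^{-1}(\tau_k)\chi_{E_k}.$$
The set $E_k$ occupies the fraction $1/\tau_k$ of each $k$-cell in $Z_k$.

\begin{prop}\label{maxest}
We have $M_\Phi w\le C$ on $Z_0$.
\end{prop}

\begin{proof}
Let $Q$ be a cube that meets $Z_0$ and at least one $E_k$. Let $i$ be the largest index with $Q\cap E_i\ne\varnothing$. By \eqref{far}, the side of $Q$ is at least $\ell_i/4$. So $Q$ is covered by $i$-cells of total measure at most $9^n|Q|$. For each such cell $R$, \eqref{dens} gives
$$\sum_{k\le i}\tau_k|E_k\cap R|=\sum_{k\le i}|Z_k\cap R|\le|R|\sum_{k\le i}\rho^{-n(i-k)}\le2|R|.$$
Hence $\av{\Phi(w)}_Q\le2\cdot9^n$. By convexity, $\|w\|_{\Phi,Q}\le2\cdot9^n$.
\end{proof}

We can now prove Theorem \ref{main}(ii). Proposition \ref{maxest} gives $\int|f|M_\Phi w\le C|Z_0|$, while
$$w(E_k)=\frac{\Phi^{-1}(\tau_k)}{\tau_k}\rho^{nk}|Z_0|.$$
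Applying Proposition \ref{below} and letting $\nu\to\infty$, we get
\begin{equation}\label{series}
\cN_\Phi(T_\Omega)\ge c\sum_{k\ge1}\rho^{nk}\frac{\Phi^{-1}(\tau_k)}{\tau_k}.
\end{equation}

Let $t_k=2^{4nN_k}$. Since $1\le\Phi^{-1}(\tau_k)\le\tau_k\le t_k$, we have
$$\frac{\Phi^{-1}(\tau_k)}{\tau_k}=\frac1{L(\Phi^{-1}(\tau_k))}\ge\frac1{L(t_k)}.$$
Consequently,
$$\int_{t_k}^{t_{k+1}}\frac{dt}{\Phi(t)\log^a(e+t)}\le\frac{CN_{k+1}^{1-a}}{L(t_k)}\le C\rho^{nk}\frac{\Phi^{-1}(\tau_k)}{\tau_k}.$$
The remaining part of $c_{\Phi,a}$ is at most $1+\log t_1$, and the first term of the series in \eqref{series} is at least $1/\tau_1$. Both numbers depend only on $n$ and $a$. Therefore $\cN_\Phi(T_\Omega)\ge c\,c_{\Phi,a}$.

\subsection{An $A_1$ weight}
It remains to prove the lower bound in Theorem \ref{A1}. Given $t\ge N_1$, choose $\nu$ with $N_\nu\le t<N_{\nu+1}$, and take the corresponding $f$. Let $X$ be the lattice of centers of all $\nu$-cells in $\R^n$, and define
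$$w(x)=\big(\dist(x,X)/\ell_\nu\big)^{-n+1/t}.$$

We first check that $[w]_{A_1}\le Ct$. We have $w\ge c$ everywhere, and the mean of $w$ over a cube of side at least $\ell_\nu$ is at most $Ct$. On a smaller cube, $w$ is the maximum of boundedly many power weights $(|x-z|/\ell_\nu)^{-n+1/t}$ with $z\in X$. Each of these has $A_1$ constant at most $Ct$.

Next, $\dist(Z_0,X)\ge\ell_\nu/4$, so $\int|f|w\le C|Z_0|$. On the other hand, $\varepsilon_\nu/\ell_\nu\ge2^{-4N_\nu}\ge2^{-4t}$, and hence
$$w(E_\nu)\ge c|Z_\nu|\int_0^{\varepsilon_\nu/\ell_\nu}r^{-1+1/t}\,dr\ge ct\rho^{n\nu}|Z_0|\ge ct^{2-a}|Z_0|.$$
By Proposition \ref{below}, $\varphi_{T_\Omega}(Ct)\ge ct^{2-a}$ for $t\ge N_1$. For bounded $t$, the same proposition with $\nu=1$ and $w\equiv1$ gives $\varphi_{T_\Omega}(t)\ge c$. Together with \eqref{A1up}, this completes the proof of Theorem \ref{A1}.

\section{Appendix}
Here we prove Proposition \ref{Lp}. The first step is a sparse bound with the $L^1$ average on the dual function. Its proof adapts the method of Conde-Alonso, Culiuc, Di Plinio and Ou \cite{CCDO}; see \cite{DHL,W} for other sparse bounds for $T_\Omega^*$.

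A family $\mathcal S$ of cubes is sparse if there are disjoint sets $E_Q\subset Q$ with $|E_Q|\ge|Q|/2$. We use the fact that $T_\Omega^*$, and hence $T^\natural$, is bounded on $L^q$ for $1<q<\infty$; see \cite{DR}.

\begin{prop}\label{sparse}
Let $\|\Omega\|_\infty\le1$ and $1<q<\infty$. If $h\in L^\infty$ and $g\in L^1$ have compact support, then
$$\int T^\natural h\,|g|\le C_{n,q}\sup_{\mathcal S}\sum_{Q\in\mathcal S}\av{|h|^q}_{3Q}^{1/q}\av{|g|}_Q|Q|,$$
where the supremum is over sparse families of dyadic cubes.
\end{prop}

\begin{proof}
There is $j_1$ such that $K_j*h=0$ on the support of $g$ for $j>j_1$. By monotone convergence, we may restrict the supremum in $T^\natural$ to $k\ge j_0$. Linearize this supremum by a measurable function $k(x)\ge j_0$, and absorb a unimodular factor into $g$. For a dyadic cube $Q$, put
$$g_j=g\chi_{\{x:\,k(x)\le j\}},\qquad\Lambda_Q=\sum_{j\le j(Q)}\int_Q(K_j*h)g_j.$$
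We have to bound the sum of $\Lambda_Q$ over the dyadic cubes of side $2^{j_1}$. Note that $\Lambda_Q=0$ if $j(Q)<j_0$. By iteration, it suffices to find, in each $Q$, disjoint dyadic subcubes $P$ such that $\sum|P|\le|Q|/2$ and
\begin{equation}\label{rec}
\Big|\Lambda_Q-\sum_P\Lambda_P\Big|\le C\av{|h|^q}_{3Q}^{1/q}\av{|g|}_Q|Q|.
\end{equation}

We may assume that $h$ is supported in $3Q$ and that both averages in \eqref{rec} equal $1$. Let $P$ run over the maximal dyadic subcubes of $Q$ with $\av{|g|}_P>C_1$ or $\av{|h|^q}_{3P}>C_1$. If $C_1=C_1(n)$ is large, then $\sum|P|\le|Q|/2$. Moreover, $\av{|g|}_P\le2^nC_1$, and $|g|\le C_1$ almost everywhere on $Q\setminus\bigcup P$. The difference in \eqref{rec} equals
$$\sum_{j\le j(Q)}\int_{Q\setminus\bigcup P}(K_j*h)g_j+\sum_P\sum_{j(P)<j\le j(Q)}\int_P(K_j*h)g_j.$$

Replace $g_j$ on each $P$ by $\av{g_j}_P$. The sum $\sum_{j(P)<j\le j(Q)}\av{g_j}_PK_j*h(x)$ is the mean over $y\in P$ of $g(y)$ times a sum of $K_j*h(x)$ over an interval of indices. Hence it is bounded by $2\av{|g|}_PT^\natural h(x)$. After the replacement, the whole expression is therefore at most $C\int_QT^\natural h\le C|Q|$.

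The error made in this replacement is $\sum_{s\ge1}\int hF_s$, where
$$F_s=\sum_{P:\,j(P)+s\le j(Q)}\check K_{j(P)+s}*\Big[\big(g_{j(P)+s}-\av{g_{j(P)+s}}_P\big)\chi_P\Big]$$
and $\check K_j(x)=K_j(-x)$. By \eqref{seeger} and the Cauchy--Schwarz inequality, $\int_{3Q}|F_s|\le C2^{-\delta_0s/2}|Q|$. So the set where $|h|\le2^{\delta_0s/4}$ contributes at most $C2^{-\delta_0s/4}|Q|$.

On the complementary set we use $|F_s|\le C2^{-sn}\sum_P\chi_{P_s}$, with the sum over the cubes $P$ that occur in $F_s$. By the maximality of these cubes, $\av{|h|^q}_{P_s}\le C_1$. Thus
$$\int_{\{|h|>2^{\delta_0s/4}\}}|hF_s|\le C2^{-\delta_0s(q-1)/4}\sum_P2^{-sn}|P_s|\le C2^{-\delta_0s(q-1)/4}|Q|.$$
Summation over $s$ gives \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Lp}]
Fix $1<q<p$ and write $v=M_\Psi w$. Let $A(t)=\Psi(t^p)$, and let $\bar A$ be the complementary Young function. For large $t$, we have $\bar A(t)\eqsim t^{p'}\log^{-\beta/(p-1)}t$. Since $\beta>p-1$, it follows that $\int_1^\infty\bar A(t)t^{-p'-1}\,dt<\infty$. By a theorem of P\'erez \cite{P2}, this condition implies that $M_{\bar A}$ is bounded on $L^{p'}$.

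Let $g\ge0$ be bounded with compact support. The generalized H\"older inequality gives
$$\av{gw}_Q\le C\|w\|_{\Psi,3Q}^{1/p}\|gw^{1/p'}\|_{\bar A,3Q}\le C\big(\inf_{3Q}v\big)^{1/p}\|gw^{1/p'}\|_{\bar A,3Q}.$$
Apply Proposition \ref{sparse} to $h$ and $gw$, and use the disjointness of the sets $E_Q$. We obtain
$$\int(T^\natural h)gw\le C\int M\big(|h|^qv^{q/p}\big)^{1/q}M_{\bar A}\big(gw^{1/p'}\big)\le C\|h\|_{L^p(v)}\|g\|_{L^{p'}(w)}.$$
The proposition follows by duality.
\end{proof}

\end{document}
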